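\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\negl}{O(k^{-\infty})}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Central limit theorems and K\"ahler--Einstein metrics]
{On central limit theorems for Gibbs measures, Slater determinants and
K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

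\begin{abstract}
We prove a central limit theorem for Berman's canonical random point
process on a compact complex manifold with ample canonical bundle, in any
dimension. The empirical measure of this process converges to the
K\"ahler--Einstein volume form. We show that its centered fluctuations are
of order $N^{-1/2}$ and asymptotically Gaussian, with covariance the inverse
of the Hessian of the Mabuchi functional. More generally, the theorem holds
for the Gibbs measures defined by the Slater determinants of an ample line
bundle, at any fixed positive temperature for which the twisting form is
semipositive. For a positively curved metric we also obtain Gaussian free
field fluctuations whenever the temperature tends to zero no faster than in
the determinantal case. The proofs combine a Ward identity with
$L^2$-estimates for $\dbar$ on the configuration space and a reduction of
covariances to pencils of divisors.
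\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected compact complex manifold of dimension $n$, equipped
with a smooth volume form $dV$ and an ample line bundle $L$. Fix a smooth
Hermitian metric $|\cdot|_0$ on $L$, with local weights $\phi_0$ and
curvature $\omega_0=i\partial\dbar\phi_0$. A basis $e_1,\dots,e_N$ of
$V:=H^0(X,kL)$ defines the \emph{Slater determinant} and a Hamiltonian,
\[
D(x_1,\dots,x_N):=\det(e_i(x_j)),\qquad H^{(N)}:=-\frac1k\log|D|_0^2 .
\]
The associated \emph{Gibbs measure} at inverse temperature $\beta>0$ is
\begin{equation}\label{eq:gibbs}
\mu^{(N)}_\beta:=e^{-\beta H^{(N)}}dV^{\otimes N}/Z_N
=|D|_0^{2\beta/k}dV^{\otimes N}/Z_N .
\end{equation}
If $L=K_X$, the metric is induced by $dV$ and $\beta=1$, this probability
measure does not depend on any choices. It is the \emph{canonical point
process} of $X$, introduced by Berman \cite{B2,B3}.

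These Gibbs measures are the main motivation for Berman's study \cite{B1} of
mean energies and large deviations. By \cite{B2} the empirical measure
$\delta_N:=N^{-1}\sum\delta_{x_i}$ satisfies a Large Deviation Principle
(LDP) as $k\to\infty$. In particular it converges in probability to
$\mu:=\omega^n/\int_X\omega^n$, where
$\omega=\omega_0+i\partial\dbar\varphi_\beta$ is the K\"ahler form solving
the Aubin--Yau equation $\mu=e^{\beta\varphi_\beta}dV$ \cite{Au,Y}. Thus
\begin{equation}\label{eq:tke}
\Ric\omega=-\beta\omega+\theta,\qquad \theta:=\beta\omega_0+\Ric dV .
\end{equation}
For the canonical process $\theta=0$, so that $\omega$ is the
K\"ahler--Einstein metric, and the rate functional is the Mabuchi functional.

Expanding the rate functional to second order leads one to expect Gaussian
fluctuations (compare the heuristic discussion in \cite[Section 7]{B4}).
However, the LDP determines logarithms of partition functions up to $o(N)$,
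whereas a central limit theorem (CLT) concerns their differences up to
$o(1)$. Moreover, for $n\geq2$ the Hamiltonian is not a sum of pair
interactions, and for $\beta\neq k$ there are no determinantal formulas for
the correlations. The purpose of this paper is to prove the CLT.

\subsection{Hypothesis}

At fixed temperature we will assume:
\begin{itemize}
\item (H) The twisting form $\theta$ in \eqref{eq:tke} is semipositive.
\end{itemize}
This holds for the canonical process. It holds for all large $\beta$ if
$\omega_0>0$, and for all $\beta>0$ if $\omega_0\geq0$ and $\Ric dV\geq0$.

\subsection{Central limit results}

Write $\Delta:=\tr_\omega i\partial\dbar$, so that $\Delta\le0$. The centered
linear statistic of a function $u$ on $X$ is
\[
Y_u:=\sum_{i=1}^Nu(x_i)-\E\sum_{i=1}^Nu(x_i).
\]

\begin{thm}\label{thm:main}
Fix $\beta>0$ and assume (H). For any real $u\in L^2(X,\mu)$ the random
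variables $N^{-1/2}Y_u$ converge in law, as $k\to\infty$, to a centered
Gaussian with variance
\[
\sigma_\beta^2(u)=\int_Xu\,\frac{-\Delta}{\beta-\Delta}\,u\;d\mu ,
\]
and $N^{-1}\E Y_u^2\to\sigma^2_\beta(u)$. Moreover,
$\sqrt N(\delta_N-\E\delta_N)$ converges in law to the corresponding Gaussian
field in the Sobolev space $H^{-t}(X)$, for any $t>n$.
\end{thm}

On functions of mean zero the covariance operator is the inverse of
$1+\beta(-\Delta)^{-1}$. The latter is the Hessian at $\mu$ of the rate
functional, the two terms coming from the entropy and the energy.

\begin{cor}\label{cor:can}
Suppose that $K_X$ is ample and let $\omega$ be the K\"ahler--Einstein metric
with $\Ric\omega=-\omega$. Let $u_1,u_2,\dots$ be real orthonormal
eigenfunctions of $-\Delta$ in $L^2(X,\mu)$, with eigenvalues $\lambda_j$.
Under the canonical point process the variables $N^{-1/2}Y_{u_j}$ converge
jointly in law to independent centered Gaussians with variances
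$\lambda_j/(1+\lambda_j)$. The number of points in any Borel set
$B\subset X$ satisfies a CLT with limiting variance $\sigma_1^2(1_B)$.
\end{cor}

Our second result concerns vanishing temperature.

\begin{thm}\label{thm:zero}
Suppose that $\omega_0$ is K\"ahler, and define $\mu$ and $\Delta$ using
$\omega:=\omega_0$. Let $\beta=\beta_k\to\infty$ with $\beta_k\leq k$. For
any real $u\in C^\infty(X)$ the random variables $(\beta_k/N)^{1/2}Y_u$
converge in law to a centered Gaussian with variance
$-\int_Xu\Delta u\,d\mu$, and their variances converge to this number.
\end{thm}

The limit is the Laplacian of the Gaussian free field. In particular the
theorem covers the ensembles with density $|D|_0^{2p}$, for any fixed
$p\in\,]0,1]$.

\subsection{Relations to previous results}

For smooth mean field interactions CLTs of this form are classical
\cite{BB}. When $n=1$ the model is essentially a two-dimensional Coulomb gas.
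For planar Coulomb gases the CLT was proved in \cite{RV,AHM} in the
determinantal case, in \cite{LS,BBNY} for $\beta_k$ proportional to $k$, and
in \cite{Se} in a wide range of regimes with $\beta_k\to\infty$. The regime
of fixed $\beta$ is treated in \cite{HL} for the logarithmic gas on the
circle. In arbitrary dimension the case $\beta_k=k$ of Theorem \ref{thm:zero}
is due to Berman \cite{B4}, under weaker assumptions on the metric and on
$u$, and the question of universality for the $\beta$-deformations is raised
there. See \cite{Io,Wu} for recent extensions, which also concern
determinantal processes. To our knowledge no CLT for \eqref{eq:gibbs} was
known when $n\geq2$ outside the determinantal case.

\subsection{Outline of the proofs}

As in \cite{Jo,AHM} we start from a Ward identity. Its error term $G$ is
obtained by applying the Kostant--Souriau operator $A$ of a function to the
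Lagrange interpolation sections of the configuration. If $A$ preserved $V$,
then $G$ would be the trace of $A$ and hence constant. The problem is to show
that $G$ is nearly constant. When $\beta_k\to\infty$ this follows from
H\"ormander's estimate on $X^N$ for the weight $|D|^{2\beta/k-2}$. The
positivity of this weight was exploited for $n=1$ in \cite{B5}.

For the canonical process the relevant curvature vanishes off $\{D=0\}$ and
this argument gives nothing. Instead we create curvature in one variable
only, which yields an endomorphism $T$ of $V$ close to $A$. Then $G-\tr T$ is
a sum of $N$ small but strongly dependent terms, and we need square root
cancellation in this sum. It comes from two inequalities, each of which gains
a factor $N^{-1/2}$.
\begin{itemize}
\item The first bounds covariances with linear statistics by Dirichlet
energies on random pencils (Section \ref{sub:pencil}). It builds on
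Oppenheim's trickle-down argument \cite{Op}. The underlying spectral
negativity is a continuous version of the log-concavity of fractional powers
of determinantal measures \cite[Theorem 1.7]{ALOV}.
\item The second is a Bessel inequality for the directions of these pencils
(Section \ref{sub:bessel}).
\end{itemize}
Exceptional configurations are handled by a quantitative bound on the mean
energy of product measures, the quantity appearing in hypothesis H1 of
\cite{B1}.

\section{Proofs of the central limit results}

\subsection{General notation}

Put $p:=\beta/k$. In the setting of Theorem \ref{thm:main} we replace
$(|\cdot|_0^2,dV)$ by $(|\cdot|_0^2e^{-\varphi_\beta},\mu)$, which leaves the
Gibbs measure unchanged. Thus in both theorems the metric on $L$, now written
$|\cdot|$, has curvature $\omega$, and in Theorem \ref{thm:main} we have
$dV=\mu$. Let $\nabla$ be the $(1,0)$-part of the Chern connection on $kL$
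and $\|\cdot\|$ the $L^2(\mu)$-norm on $V$. We define $D$ using an orthonormal
basis. For a subspace $W\subset V$, points of the projective space $\PP(W)$
are represented by unit sections, and $\lambda_W$ is the unitarily invariant
probability measure on $\PP(W)$.

The integer $k$ is always assumed large. Positive constants $C,c$ may depend
on the geometric data and the test function, but not on $k$ or on the
parameter $b$ introduced below. We write $\negl$ for a quantity which is
$O(k^{-j})$ for every $j$, when $b$ is fixed.

If $D(x_1,\dots,x_N)\neq0$, let $s_i\in\PP(V)$ be the section vanishing at
all $x_j$ with $j\neq i$. Given these $x_j$, the law of $x_i$ is
\begin{equation}\label{eq:cond}
|s_i|^{2p}dV/\Psi(s_i),\qquad\Psi(s):=\int_X|s|^{2p}dV .
\end{equation}

\subsection{Preliminaries}

We will use the following known results.

\smallskip\noindent
(P1) \cite[Th\'eor\`eme 5.1]{De}. Consider a line bundle on a projective
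manifold of dimension $d$, with a singular metric $e^{-\Phi}$ such that
$i\partial\dbar\Phi\geq\gamma$ for a smooth form $\gamma\geq0$. If $\alpha$
is a $\dbar$-closed $(d,1)$-form with values in the bundle and
$\int|\alpha|_\gamma^2e^{-\Phi}<\infty$, then $\alpha=\dbar U$ with
$\int|U|^2e^{-\Phi}\leq\int|\alpha|^2_\gamma e^{-\Phi}$. Here
$|\alpha|_\gamma\in[0,\infty]$ is the norm dual to $\gamma$ on the
$(0,1)$-part.

\smallskip\noindent
(P2) \cite[Section 3.1]{MV}. Let $g$ be holomorphic on a ball $B\subset\C^n$,
with $\sup|g|=1$ and $dg\neq0$ on $\{g=0\}$, and let $0<\epsilon\leq1$. A
holomorphic function $f$ on $\{g=0\}$ for which the right hand side below is
finite has a holomorphic extension $F$ with
\[
\int_B|F|^2|g|^{2\epsilon-2}\leq\frac{C_n}\epsilon
\int_{\{g=0\}}|f|^2|dg|^{-2}.
\]

\smallskip\noindent
(P3) \cite[Theorem 1.1]{DLM}. There is an integer $m_0\ge2$ such that the
normalized Bergman measure of $V$ for the norm of $L^2(e^{-k\psi}\mu)$ is
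$(1+O(1/k))\mu_\psi$, uniformly for $\|\psi\|_{C^{m_0}}\leq c$. Here
$\mu_\psi:=(\omega+i\partial\dbar\psi)^n/\int\omega^n$.

\smallskip\noindent
(P4) \cite[Theorem 4.4.5]{Ho}. If $\varphi<1$ is plurisubharmonic (psh) on
the unit ball of $\C^n$ and $\varphi(0)=0$, then
$\int_{|z|<1/2}e^{-\varphi}\leq C_n$.

\smallskip\noindent
(P5) \cite[Appendix A2]{BEHW}. Take $j\geq\max(d+1,8/\gamma)$ independent
samples from a probability measure on $\R^d$. The probability that some
half-space of measure at least $\gamma$ contains no sample is at most
$2(2ej/(d+1))^{d+1}2^{-\gamma j/2}$.

\smallskip
Recall also that the $\omega$-psh functions with supremum $0$ form a bounded
subset of the Sobolev space $W^{1,1}(X)$. This applies to
$k^{-1}\log(|s|^2/\sup|s|^2)$ for $0\neq s\in V$. Together with (P3) and
Hadamard's inequality it gives, for unit sections $s$,
\begin{equation}\label{eq:basic}
1\leq\sup|s|^2\leq CN,\qquad|D|^2\leq(CN)^N,\qquad
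c\leq\Psi(s)\leq C\ \ (\beta\text{ fixed}).
\end{equation}
Next, $\Delta|s|^2=|\nabla s|^2-nk|s|^2$ implies that, for $0<t\le1$ and
$\delta>0$,
\[
\Delta(|s|^2+\delta)^t\geq t^2(|s|^2+\delta)^{t-1}|\nabla s|^2
-nkt(|s|^2+\delta)^t .
\]
Integrating against $dV$ and letting $\delta\to0$ we get
\begin{equation}\label{eq:fisher}
\int_X|\nabla s|^2|s|^{2t-2}dV\leq\frac{Ck}t\int_X|s|^{2t}dV,
\qquad p\leq t\leq1 .
\end{equation}
In particular $\E|(\nabla s_i/s_i)(x_i)|^2\leq Ck^2/\beta$.

\subsection{The Ward identity}

Fix a real $\chi\in C^\infty(X)$. Writing
$\omega=i\sum g_{j\bar l}\,dz_j\wedge d\bar z_l$, set
\[
\xi:=\sum g^{j\bar l}\,\frac{\partial\chi}{\partial\bar z_l}\,
\frac{\partial}{\partial z_j},\qquad As:=\chi s+\frac1k\nabla_\xi s .
\]
The curvature of $kL$ cancels the term $s\,\dbar\chi$ in $\dbar(As)$, so that
\begin{equation}\label{eq:dbarA}
\dbar(As)=\frac1k\sum_j\dbar\xi^j\,\nabla_js,\qquad s\in V .
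\end{equation}
Let $\Xi$ be the vector field $(\xi(x_1),\dots,\xi(x_N))$ on $X^N$ and let
$\dv$ denote the divergence with respect to $dV$. Put
\begin{equation}\label{eq:GS}
G:=\sum_{i=1}^N\frac{As_i}{s_i}(x_i),\qquad
S:=\sum_{i=1}^N(\dv\xi-\beta\chi)(x_i)+\beta G .
\end{equation}
Note that $GD=\sum_iA_{x_i}D$ is a smooth antisymmetric section, and that
$\E|G|^2\leq CN^2$ by \eqref{eq:fisher}. Off $\{D=0\}$ the function $S$ is
the divergence of $\Xi$ with respect to the Gibbs measure. Hence
\begin{equation}\label{eq:ward}
\E[SF]=-\E[\Xi F]
\end{equation}
whenever $F$ is smooth off $\{D=0\}$, $F\in L^2$ and $\Xi F\in L^1$. To
justify this, fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on
$]-\infty,-2]$ and $\zeta=1$ on $[-1,\infty[$. Integrate by parts with $F$
replaced by $\zeta(t\log|D|^2)F$ and let $t\downarrow0$. The extra term is
$O(t)$ by \eqref{eq:fisher}. In particular $\E S=0$.

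\begin{lem}\label{lem:stein}
Assume that $\delta_N\to\mu$ in probability. Let $u$ be smooth and real and
let $t_k>0$ satisfy $\E Y_u^2=O(N/t_k)$ and $\E|Y_u+S/t_k|^2=o(N/t_k)$. Then
$\hat Y:=(t_k/N)^{1/2}Y_u$ converges in law to a centered Gaussian with
variance $\sigma^2=-\int u\Delta\chi\,d\mu$, and $\E\hat Y^2\to\sigma^2$.
\end{lem}

\begin{proof}
The variables $N^{-1}\sum(\xi u)(x_i)$ are bounded and tend in probability to
$\int\xi u\,d\mu=\sigma^2$. For $\phi(y)=y$ or $\phi(y)=e^{i\tau y}$,
formula \eqref{eq:ward} therefore gives
$\E[\hat Y\phi(\hat Y)]=\sigma^2\E[\phi'(\hat Y)]+o(1)$, locally uniformly in
$\tau$. The first choice gives the variance. The second shows that the
derivative of $e^{\sigma^2\tau^2/2}\,\E e^{i\tau\hat Y}$ tends to zero
locally uniformly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:zero}}

View sections $U$ of $(kL)^{\boxtimes N}$ as top degree forms with values in
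$(kL-K_X)^{\boxtimes N}$. The norm $\int|U|^2|D|^{2p-2}dV^{\otimes N}$ comes
from a singular metric on the latter bundle. Since $p\le1$, its curvature
dominates the sum over the factors of
$\beta\omega+\Ric dV\geq\beta\omega/2$.

Let $F$ be a symmetric function such that $FD$ is smooth. Solve
$\dbar U=\dbar(FD)$ by (P1) and antisymmetrize $U$, which does not increase
its norm. Then $FD-U$ is holomorphic and antisymmetric, hence a constant
multiple of $D$. This proves
\[
\Var F\leq\frac2\beta\,\E|\dbar F|^2 .
\]
Thus $\E|Y_f|^2=O(N/\beta)$ for any smooth $f$. By \eqref{eq:dbarA} and
\eqref{eq:fisher} also $\Var G\leq CN/\beta^2$. Taking $\chi=u$ in
\eqref{eq:GS} we obtain
\[
\E|Y_u+S/\beta|^2=\E|G-\E G+Y_{\dv\xi}/\beta|^2\leq CN/\beta^2 .
\]
Finally, $\delta_N\to\mu$ in probability by the LDP of \cite{B2} for
$\beta_k\to\infty$. So Lemma \ref{lem:stein} applies with $t_k=\beta_k$.\qed

\medskip
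From now on $\beta$ is fixed and $dV=\mu$.

\subsection{Mean energy and tame sections}

\begin{lem}\label{lem:mean}
If $\|\psi\|_{C^{m_0}}$ is sufficiently small and $\mu':=(1+\Delta\psi)\mu$,
then
\[
-\frac1{kN}\int_{X^N}\log|D|^2\,d\mu'^{\otimes N}\leq
C\|\psi\|_{C^2}^2+Ck^{-c}.
\]
\end{lem}

\begin{proof}
Let $y=(y_1,\dots,y_N)$ have the determinantal law
$|D|^2e^{-k\sum\psi(y_i)}\mu^{\otimes N}/Z_\psi$, with expectation $\E_\psi$.
Its entropy relative to $\mu^{\otimes N}$ is nonnegative, and Jensen's
inequality gives $\log Z_\psi\geq-k\E_0\sum\psi(y_i)$, since $Z_0=N!\ge1$.
Hence, by (P3),
\[
\E_\psi\log|D(y)|^2\geq k(\E_\psi-\E_0)\sum\psi(y_i)
\geq-CkN(\|\psi\|_{C^2}^2+1/k).
\]

Let $0<r<\delta$ be small. Partition $X$ into $O(r^{-2n})$ cells of diameter
at most $r$. Assign to each cell a chart, from a fixed finite atlas, which
contains a neighborhood of fixed size of the cell. For $x\in X$ let
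$\varrho_x$ be a standard radial mollifier of radius $\delta$ centered at
$x$, in the chart of the cell of $x$. Consider the symmetric functional
\[
\mathcal M(\varrho_1,\dots,\varrho_N):=\frac1k\int\log|D|^2\,
d\varrho_1\cdots d\varrho_N
\]
of probability measures with bounded densities. The submean inequality in each
variable gives
\[
\mathcal M(\varrho_{y_1},\dots,\varrho_{y_N})\geq
k^{-1}\log|D(y)|^2-CN\delta^2.
\]
Replacing one argument $\varrho$ by $\varrho'$ changes $\mathcal M$ by at
most $\|\varrho-\varrho'\|_*:=\sup|\int\varphi\,d(\varrho-\varrho')|$, where
$\varphi$ ranges over the $\omega$-psh functions with supremum $0$. This is
at most $C$ times the sup-norm of the density of $\varrho-\varrho'$.

Let $z_1,\dots,z_N$ be independent with law $\mu_\psi$. For both $y$ and $z$
the number of points in a cell has variance at most its mean. So the $y_i$ can
be matched with $z_j$'s in the same cells, leaving an expected number at most
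$C(\sqrt Nr^{-n}+N/k)\le CNr^{-n}k^{-1/2}$ unmatched. A matched replacement
costs $Cr\delta^{-2n-1}$ and an unmatched one costs $C\delta^{-2n}$.

The expectation of $\mathcal M(\varrho_{z_1},\dots,\varrho_{z_N})$ is
$\mathcal M(\bar\varrho,\dots,\bar\varrho)$, where
$\bar\varrho=\int\varrho_x\,d\mu_\psi(x)$. The $W^{1,1}$-bound gives
$\|\bar\varrho-\mu_\psi\|_*\leq C\delta$, and
$\|\mu_\psi-\mu'\|_*\leq C\|\psi\|^2_{C^2}$. Altogether the quantity in the
lemma is at most
\[
C\big(\|\psi\|_{C^2}^2+\delta+r\delta^{-2n-1}
+\delta^{-2n}r^{-n}k^{-1/2}\big).
\]
Take $r=\delta^{2n+2}$ and $\delta=k^{-c}$ with $c$ small.
\end{proof}

Taking $\psi=0$ and using Jensen's inequality we get
$\log Z_N\geq-CNk^{-c}$. Therefore, by \eqref{eq:basic},
\begin{equation}\label{eq:density}
\mu_\beta^{(N)}\leq e^{CNk^{-c}}\mu^{\otimes N}.
\end{equation}

From now on $W$ denotes the space of sections vanishing at $x_3,\dots,x_N$.
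Almost surely it is a pencil, i.e.\ $\dim W=2$, and it contains $s_1$ and
$s_2$.

\begin{defn}
Given constants $c_0,C_0$, put $a:=c_0(\log k)^2/k$. A unit section $s$ is
\emph{tame} if $\int|s|^{-2a}d\mu\leq C_0$. A pencil is tame if all its unit
sections are tame.
\end{defn}

For fixed $\delta,b>0$ we have, uniformly in tame $s$,
\begin{equation}\label{eq:tame}
\mu\{|s|^2\le e^{-\delta k}\}=\negl,\qquad\int_X|s|^{-2b/k}d\mu\leq2 .
\end{equation}

\begin{prop}\label{prop:tame}
For suitable $c_0,C_0$ the pencil $W$ is tame with probability $1-\negl$.
\end{prop}

\begin{proof}
Put $\rho:=1/\log k$ and let $B$ be a ball of radius $\rho$. We claim that,
outside a set of $\mu^{\otimes N}$-measure at most $\exp(-N\rho^{C})$,
\begin{equation}\label{eq:sampling}
\sup_X|f|^2\leq e^{C\rho^2k}\sup_B|f|^2\qquad\text{for all }f\in W .
\end{equation}
Grant this, and cover $X$ by $O(\rho^{-2n})$ such balls. By
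\eqref{eq:density}, with Gibbs probability $1-\negl$ the inequality holds for
all of them. For a unit $f\in W$ the $\omega$-psh function
$\varphi=k^{-1}\log(|f|^2/\sup|f|^2)\le0$ is then $\geq-C\rho^2$ at some
point of each ball $B$. Rescale by a multiple of $\rho$ around this point and
apply (P4) to $c\rho^{-2}\varphi$, corrected by a bounded quadratic function.
We get $\int_Be^{-c_0\varphi/\rho^2}d\mu\leq C\rho^{2n}$. Summing over the
balls and using $\sup|f|\geq1$ shows that $f$ is tame.

To prove the claim, let $\nu$ be a smooth probability measure supported in
$B$ whose density has $C^{m_0}$-norm at most $\rho^{-C}$. Put $\eta:=\rho^K$,
with $K$ a large constant, and $\mu':=(1-\eta)\mu+\eta\nu$. Then
$\mu'=(1+\Delta\psi)\mu$ with $\|\psi\|_{C^{m_0}}\leq\eta^{3/4}$. Let the
$x_i$ be independent with law $\mu$ and mark each index independently with
probability $\eta$. Set $z_i=x_i$ if $i$ is unmarked, and let $z_i$ be an
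independent sample from $\nu$ otherwise. The $z_i$ are then independent with
law $\mu'$.

Let $\kappa$ be the number of squared singular values below $e^{-\rho^2k}$ of
the evaluation map $V\to\C^N$ at the $z_i$. All squared singular values are
at most $CN^2$, so
\[
\log|D(z)|^2\leq-\kappa\rho^2k+N\log(CN^2).
\]
Lemma \ref{lem:mean} gives
$\E\kappa\leq CN\eta^{3/2}\rho^{-2}\leq N\eta^{5/4}/2$. Changing one $z_i$ is
a perturbation of rank one, which changes $\kappa$ by at most $1$. By the
bounded differences inequality, $\kappa\leq N\eta^{5/4}$ except with
probability $\exp(-cN\eta^{5/2})$. Let $M$ be the evaluation map at
$z_3,\dots,z_N$. By interlacing there is then a subspace $V_0\subset V$,
depending only on $z$, such that
\[
\dim V_0\leq N\eta^{5/4}+2,\qquad
\|f\|^2\leq e^{\rho^2k}\|Mf\|^2\quad\text{for }f\perp V_0 .
\]

Except with probability $e^{-c\eta N}$ there are at least
$j:=\lceil\eta N/2\rceil$ marked indices $i\geq3$. Given $z$ and the marks,
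the corresponding points $x_i$ are independent with law $\mu$. We call them
spare points. If $f\in V_0$ and $\sup|f|=1$, the submean inequality at a
maximum point and Markov's inequality give
$\mu\{|f|\geq e^{-C\rho^2k}\}\geq c\rho^{2n}$. Trivialize $kL$ by a
measurable unit frame. For some fourth root of unity $\vartheta$ the set
$\{\operatorname{Re}(\vartheta f)\geq e^{-C\rho^2k}/2\}$ has measure at least
$c\rho^{2n}/4$. It is the preimage of a real half-space under the evaluation
map $X\to V_0^*$. For $K$ large we have
$\eta^{1/4}\log(1/\eta)=o(\rho^{2n})$. Hence (P5) shows that, except with
probability $\exp(-c\rho^{2n}\eta N)$,
\[
\sup_X|f|\leq2e^{C\rho^2k}\max_{x_i\text{ spare}}|f(x_i)|
\qquad\text{for all }f\in V_0 .
\]

Now write $f\in W$ as $f_1+f_2$ with $f_1\in V_0$ and $f_2\perp V_0$. We take
$V_0$ to be spanned by singular vectors of $M$, so
$\|Mf_2\|^2\le\|Mf\|^2\leq N\sup_B|f|^2$. This bounds $f_2$. At the spare
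points $f_1=-f_2$, which bounds $f_1$. Together with \eqref{eq:basic} this
proves \eqref{eq:sampling}.
\end{proof}

By \eqref{eq:cond}, \eqref{eq:basic}, \eqref{eq:tame} and Proposition
\ref{prop:tame},
\begin{equation}\label{eq:one}
\text{the law of }x_1\text{ tends to }\mu\text{ in total variation.}
\end{equation}

\subsection{Reduction of covariances to pencils}\label{sub:pencil}

For $2\le j\le N$ let $\F_j$ be the $\sigma$-algebra generated by
$x_{j+1},\dots,x_N$, and let $\mu_j$ be the law of $x_1$ given $\F_j$. Let
$L^2_0(\mu_j)$ be the space of real square integrable functions with mean
zero.

We first condition on $\F_2$. For an orthonormal basis $(s,\ell)$ of $W$ put
$w:=(|s|^2+|\ell|^2)^{1/2}$, which does not depend on the basis. If
$w(x)\neq0$, let $\pi(x)\in\PP(W)$ be the section vanishing at $x$. Thus
$s_1=\pi(x_2)$. The chordal distance $d(s,s')=\|s\wedge s'\|$ embeds $\PP(W)$
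isometrically as a sphere in $\R^3$, and $|s(x)|=w(x)d(s,\pi(x))$. The
conditional law of $(x_1,x_2)$ is
\[
Z_W^{-1}\,d(\pi(x_1),\pi(x_2))^{2p}\,(w^{2p}\mu)^{\otimes2},
\qquad\text{so that}\qquad
\mu_2=Z_W^{-1}(\Psi\circ\pi)\,w^{2p}\mu .
\]
By \eqref{eq:basic} we have $c\leq Z_W\leq C$, and $\mu_2$ is comparable to
$w^{2p}\mu$. For $v\in L_0^2(\mu_2)$ and a complex valued
$\phi\in H^1(\PP(W))$ set
\[
\mathcal H(v):=-\E[v(x_1)v(x_2)\,|\,\F_2],\qquad
\mathcal D(\phi):=\int_{\PP(W)}|\dbar\phi(s)[\ell]|^2d\lambda_W(s).
\]
Here $\dbar\phi(s)[f]:=\partial_{\bar t}\phi(s+tf)|_{t=0}$, and $\ell$ always
completes $s$ to an orthonormal basis of $W$. Since $\partial\phi$ and
$\dbar\phi$ have the same $L^2$-norm, $\mathcal D$ is a constant multiple of
the Dirichlet energy.

\begin{lem}\label{lem:pencil}
We have $\mathcal H(v)\geq0$. If $W$ is tame and $\phi\in H^1(\PP(W))$ is
bounded, then
\[
\big|\E[\phi(s_1)v(x_2)\,|\,\F_2]\big|^2\leq C\,\mathcal D(\phi)
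\big(k\,\mathcal H(v)+\negl\|v\|^2_{L^2(\mu_2)}\big).
\]
\end{lem}

\begin{proof}
Put $\sigma:=\pi_*(vw^{2p}\mu)$ and $\tau:=\pi_*(w^{2p}\mu)$. Write
$\sigma(1)$ for the total mass of $\sigma$ and
$\sigma_0:=\sigma-\sigma(1)\lambda_W$. Since Gaussian kernels are positive
definite, $I(t):=\iint e^{-td^2}d\sigma_0\,d\sigma_0\geq0$. Hence
\[
\mathcal E(\sigma,\sigma):=-\iint d^{2p}\,d\sigma_0\,d\sigma_0
=\frac p{\Gamma(1-p)}\int_0^\infty I(t)\frac{dt}{t^{1+p}}
\]
defines a nonnegative quadratic form on signed measures. With
$c_p:=\int d(s,\cdot)^{2p}d\lambda_W\le1$ we have
\[
\iint d^{2p}\,d\sigma\,d\sigma'=c_p\,\sigma(1)\sigma'(1)
-\mathcal E(\sigma,\sigma')
\]
for any two signed measures. For the pairs $(\sigma,\sigma)$, $(\sigma,\tau)$
and $(\tau,\tau)$ the left hand side equals $-Z_W\mathcal H(v)$, $0$ and
$Z_W$. The Cauchy--Schwarz inequality for $\mathcal E$ thus gives
$c_p^2\sigma(1)^2\tau(1)^2\leq\mathcal E(\sigma,\sigma)(c_p\tau(1)^2-Z_W)$,
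which rearranges to
\begin{equation}\label{eq:reverse}
0\le\mathcal E(\sigma,\sigma)\leq c_p\tau(1)^2\,\mathcal H(v).
\end{equation}
This proves the first assertion. Note that $\tau(1)\leq C$.

Suppose that $W$ is tame. Then
$\int d(s,\cdot)^{-2a}d\tau=\int|s|^{-2a}w^{2a+2p}d\mu\leq C$ for all $s$,
and the same holds with $\lambda_W$ in place of $\tau$. By Schur's test
$\iint d^{-2a}\,d|\sigma_0|\,d|\sigma_0|\leq C\|v\|^2_{L^2(\mu_2)}$. The
squared $H^{-1}$-norm of $\sigma_0$ is comparable to its logarithmic energy
$\int_0^\infty I(t)\,dt/t$. Split this integral at $t=e^k$. On the first part
use $t^p\leq e^\beta$ and \eqref{eq:reverse}, and on the second use
$e^{-td^2}\leq(td^2)^{-a}$. We obtain
\begin{equation}\label{eq:Hminus}
\|\sigma_0\|_{H^{-1}}^2\leq Ck\,\mathcal H(v)
+Ca^{-1}e^{-ak}\|v\|^2_{L^2(\mu_2)},\qquad a^{-1}e^{-ak}=\negl .
\end{equation}

Subtracting a constant from $\phi$ we may assume that
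$\int\phi\Psi\,d\lambda_W=0$. Then $\|\phi\|^2_{H^1}\leq C\mathcal D(\phi)$,
and the expectation in the lemma equals $Z_W^{-1}\int\phi\Psi\,d\sigma_0$. It
remains to see that $\|\phi\Psi\|_{H^1}\leq C\|\phi\|_{H^1}$. The function
$f\mapsto\log\int|f|^{2p}d\mu$ is psh on $W$. So $\log\Psi$ is a uniformly
bounded function on $\PP(W)$ with Laplacian $\geq-C$. After smoothing
$\log\Psi$ by convolution, the Laplacian of $\Psi$ is thus at least
$c|d\Psi|^2-C$. Multiplying by $|\phi|^2$ and integrating by parts gives
\[
c\int|\phi|^2|d\Psi|^2\leq C\int|\phi|^2+2\int|\phi|\,|d\phi|\,|d\Psi| .
\]
Hence $\int|\phi|^2|d\Psi|^2\leq C\|\phi\|_{H^1}^2$, uniformly in the
smoothing.
\end{proof}

\begin{lem}\label{lem:trickle}
Let $u\in L^2(\mu)$ be real and $u_0:=u-\E u(x_1)$. Then
\begin{equation}\label{eq:var}
\E Y_u^2\leq CN\|u\|^2_{L^2(\mu)} .
\end{equation}
Moreover, there is an $\F_2$-measurable random function $v\in L^2_0(\mu_2)$
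with
\[
\E\,v(x_2)^2\leq C\|u\|^2_{L^2(\mu)},\qquad
\E\,\mathcal H(v)\leq\frac CN\|u\|^2_{L^2(\mu)},
\]
such that $\E[Q\,u_0(x_2)]=\E[Q\,v(x_2)]$ for every bounded symmetric
function $Q$ of $x_2,\dots,x_N$.
\end{lem}

\begin{proof}
Given $\F_j$ the points $x_1,\dots,x_j$ are exchangeable. So
$K_jg(x):=\E[g(x_1)\,|\,\F_j,\,x_j=x]$ defines a self-adjoint contraction of
$L_0^2(\mu_j)$. For $j\geq3$ and $g\in L^2_0(\mu_j)$ the function
$\tilde g:=g-(K_jg)(x_j)$ lies in $L_0^2(\mu_{j-1})$, and
\begin{equation}\label{eq:tilde}
\E[\tilde g(x_1)\tilde g(x_2)\,|\,\F_j]=\langle g,(K_j-K_j^2)g\rangle,
\qquad\E[\tilde g(x_2)^2\,|\,\F_j]\leq\langle g,g\rangle .
\end{equation}
We claim that $K_j\leq0$ almost surely. For $j=2$ this is Lemma
\ref{lem:pencil}. If it holds for $j-1$, then $K_j-K_j^2\leq0$, so the
spectrum of $K_j$ lies in $[-1,0]\cup\{1\}$. If $1$ were in the spectrum it
would be isolated, and hence an eigenvalue. But $K_jg=g$ forces
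$g(x_1)=g(x_2)$ almost surely. As the joint density is positive almost
everywhere, $g$ is then constant, so $g=0$. This proves the claim. Since
\[
0\leq\E Y_u^2=N\langle u_0,u_0\rangle+N(N-1)\langle u_0,K_Nu_0\rangle
\]
and $\mu_N\le C\mu$, we get \eqref{eq:var} as well as
$-\langle u_0,K_Nu_0\rangle\leq C\|u\|^2_{L^2(\mu)}/N$.

Put $v_N:=u_0$ and define recursively $v_{j-1}:=\tilde g$ with
$g:=(1-K_j)^{-1}v_j$. This is measurable, because $(1-K_j)^{-1}$ is the limit
of a fixed sequence of polynomials in $K_j$. By the symmetry of $Q$ in $x_2$
and $x_j$,
\[
\E[Q\,v_{j-1}(x_2)]=\E[Q\,(g-K_jg)(x_2)]=\E[Q\,v_j(x_2)].
\]
By \eqref{eq:tilde} and $K_j\leq0$ we have
$\E\,v_{j-1}(x_2)^2\leq\E\,v_j(x_2)^2$ and
\[
-\E[v_{j-1}(x_1)v_{j-1}(x_2)]=\E\langle v_j,-K_j(1-K_j)^{-1}v_j\rangle
\leq-\E[v_j(x_1)v_j(x_2)].
\]
So $v:=v_2$ has the required properties.
\end{proof}

\subsection{A Bessel inequality}\label{sub:bessel}

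Call $s\in\PP(V)$ \emph{smooth} if its divisor $X_s$ is reduced and smooth.
In that case let $\nu_s:=\lim_{t\to0}t^{-2}1_{\{|s|<t\}}\mu$. This is a fixed
multiple of $|\nabla s|^{-2}$ times the area measure of $X_s$. Put
\[
\|f\|_s^2:=\int_{X_s}|f|^2d\nu_s .
\]
This is a norm on the orthogonal complement $s^\perp\subset V$, since a
section vanishing on $X_s$ is a multiple of $s$.

For $y\in X^j$ let $J(y)$ be the norm of the exterior product of the $j$
evaluation functionals, and let $V_y\subset V$ be their common kernel. For
$j\in\{N-2,N-1\}$ and $F\geq0$ we have
\begin{equation}\label{eq:incidence}
\int_{X^j}\int_{\PP(V_y)}F\,d\lambda_{V_y}\,d\mu^{\otimes j}
=\frac1{(N-1)!}\int_{\PP(V)}\int_{X_s^j}F\,J^2\,d\nu_s^{\otimes j}\,
d\lambda_V .
\end{equation}
Indeed, suppose that $F(y,s)$ is continuous with compact support in the set
where $J(y)\neq0$ and $s$ is smooth. Then both sides compute, up to the factor
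$(N-1)!$, the limit of $t^{-2j}$ times the integral of $F$ over
$\{\max_i|s(y_i)|<t\}$ with respect to $\mu^{\otimes j}\otimes\lambda_V$. The
remaining pairs are a null set for both sides. For the left hand side this
holds because the pairs with $J(y)\neq0$ and $s\in\PP(V_y)$ form a connected
complex manifold, in which those with $s$ not smooth form a proper analytic
subset. In particular, almost surely, $s_1$ and almost all $s\in\PP(W)$ are
smooth. The same computation on a pencil gives
\begin{equation}\label{eq:coarea}
\int_XF\,d\mu=\int_{\PP(W)}\int_{X_s}F\,|\ell|^2d\nu_s\,d\lambda_W(s).
\end{equation}
Note that $|\ell|=w$ on $X_s$.

\begin{lem}\label{lem:bessel}
Let $h_s\in V$ depend measurably on $s$. For an orthonormal basis $(s,\ell)$
of $W$ put
\[
\gamma_1(s)[\ell]:=\int_{X_s}\langle h_s,\ell\rangle\min(1,2w^{2p})\,d\nu_s .
\]
Then
\[
\E\int_{\PP(W)}|\gamma_1|^2d\lambda_W\leq\frac CN\,\E\|h_{s_1}\|^2_{s_1}.
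\]
\end{lem}

\begin{proof}
Fix a smooth $s$. For $(x_1,\dots,x_N)\in X_s^N$ let $c_i$ be the Slater
determinant of an orthonormal basis of $s^\perp$ at the points other than
$x_i$. Put $y=(x_3,\dots,x_N)$. For a suitable unit section
$\ell\in V_y\cap s^\perp$ we have $c_1=J(y)\ell(x_2)$ and
$c_2=J(y)\ell(x_1)$. For $t>0$ consider the antisymmetric section
\[
\sum_{i=1}^N(-1)^i\,h_s(x_i)\,c_i\,1_{\{|c_i|>t\}}
\]
and expand its squared norm in $L^2(\nu_s^{\otimes N})$. There are $N$ equal
diagonal terms and $N(N-1)$ equal cross terms. Since the total is nonnegative,
\[
(N-1)\int_{X_s^{N-2}}J^2\Big|\int_{X_s}\langle h_s,\ell\rangle
1_{\{J|\ell|>t\}}d\nu_s\Big|^2\leq\|h_s\|_s^2\int_{X_s^{N-1}}J^21_{\{J>t\}},
\]
where the outer integrals are taken with respect to powers of $\nu_s$.
Integrate this against $d(t^{2p})$. On the left keep only the range
$(t/J)^{2p}\leq1/2$ and apply the Cauchy--Schwarz inequality. This gives
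\[
\frac{N-1}2\int_{X_s^{N-2}}J^{2+2p}|\gamma_1|^2\leq
\|h_s\|_s^2\int_{X_s^{N-1}}J^{2+2p}.
\]
Now integrate over $s$ and apply \eqref{eq:incidence} to both sides. The
lemma follows, because $(x_3,\dots,x_N)$ has density $Z_WJ^{2p}/Z_N$ and
$(x_2,\dots,x_N)$ has density $\Psi(s_1)J^{2p}/Z_N$, where $Z_W\leq C$ and
$\Psi\geq c$.
\end{proof}

\subsection{Approximation of $A$ by an endomorphism}

Fix $b\geq\max(1,\beta)$ and put $\epsilon:=b/k$. We take $k$ large depending
on $b$. The next proposition is the only place where (H) is used.

\begin{prop}\label{prop:T}
There is a linear map $T:V\to V$ such that $R:=A-T$ satisfies
\[
\E\,\mathsf r(s_1)^2\leq\frac C{b^2},\qquad\text{where}\quad
\mathsf r(s)^2:=\int_X\Big|\frac{Rs}s\Big|^2|s|^{2p+2\epsilon}d\mu .
\]
\end{prop}

\begin{proof}
Let $\mathbf s:=D(\cdot,x_2,\dots,x_N)$, a holomorphic section of
$V\otimes(kL)^{\boxtimes(N-1)}$. Thus $s_1=\mathbf s/\|\mathbf s\|$. On
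sections $U$ of $(kL)^{\boxtimes N}$ consider the squared norm
\[
\mathcal N(U):=\int_{X^N}|U|^2\,|D|^{2p+2\epsilon-2}\,
\|\mathbf s\|^{-2\epsilon}\,d\mu^{\otimes N}.
\]
It comes from a singular metric on $(kL-K_X)^{\boxtimes N}$. In holomorphic
frames $\log|D|^2$ and $\log\|\mathbf s\|^2$ are psh, and they enter the
weight with the nonnegative coefficients $1-p-\epsilon$ and $\epsilon$. If a
subscript $i$ denotes pullback from the $i$th factor, the curvature is
therefore at least
\[
\sum_{i=1}^N\big((\beta+b)\omega+\Ric\omega\big)_i-b\sum_{i=2}^N\omega_i
=b\,\omega_1+\sum_{i=1}^N\theta_i\geq b\,\omega_1 .
\]
The smooth section $U_0:=(A\mathbf s)(x_1)$ is holomorphic in
$x_2,\dots,x_N$. By \eqref{eq:dbarA},
$|\dbar U_0|^2_{b\omega_1}\leq Cb^{-1}k^{-2}|\nabla\mathbf s(x_1)|^2$. Apply
(P1), and then \eqref{eq:fisher} in the variable $x_1$ with $t=p+\epsilon$.
Since $\sup|s_1|^{2\epsilon}\leq2$, we obtain a solution of
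$\dbar U=\dbar U_0$ with $\mathcal N(U)\leq Cb^{-2}Z_N$.

We may antisymmetrize $U$ in $x_2,\dots,x_N$. Then $U_0-U$ is holomorphic and
belongs to $V\otimes\Lambda^{N-1}V$. The components of $\mathbf s$ form a
basis of $\Lambda^{N-1}V$, so $U_0-U=(T\mathbf s)(x_1)$ for an endomorphism
$T$. Finally
$\mathcal N(U)/Z_N=\E[\mathsf r(s_1)^2/\Psi(s_1)]$ by \eqref{eq:cond}.
\end{proof}

\begin{lem}\label{lem:OT}
Let $s$ be smooth and tame, let $f\in V$ and put $m:=f/s-\int(f/s)\,d\mu$.
Then $\|m\|_{L^1(\mu)}\leq C\sqrt k\,\|f\|_s$. For any fixed $b\geq\beta$ and
any Borel set $\Omega\subset X$,
\begin{equation}\label{eq:OT}
\int_\Omega|m|^2|s|^{2b/k}d\mu\leq\Big(\frac Cb+C_b\,\mu(\Omega)\Big)
k\,\|f\|_s^2 ,
\end{equation}
where $C_b$ may depend on $b$. Moreover, if $\ell\perp s$ is a unit section,
then
\begin{equation}\label{eq:L1}
\int_X(1+|\ell/s|)\,d\mu\leq k^C\|\ell\|_s .
\end{equation}
\end{lem}

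\begin{proof}
The current $\dbar m$ is carried by $X_s$. Its mass is at most $C$ times the
area integral of $|f|/|\nabla s|$. As $X_s$ has area $O(k)$, this is at most
$C\sqrt k\|f\|_s$. The $L^1$-bound follows, since the gradient of the Green
function of $X$ is uniformly integrable.

Cover $X$ by coordinate balls $B_j$ of radius $c/\sqrt b$ whose doubles have
uniformly bounded overlap. On $2B_j$ choose a frame of $L$ whose weight is
$O(1/b)$. Let $g$ be the function representing $s$, divided by its sup-norm
on $2B_j$. Then $|g|^{2b/k}\geq c|s|^{2b/k}$ by \eqref{eq:basic}. Extend the
restriction of $mg$ to $\{g=0\}$ by (P2) and divide the extension by $g$. We
obtain meromorphic functions $m_j$ such that $m-m_j$ is holomorphic on $2B_j$
and
\[
\sum_j\int_{2B_j}|m_j|^2|s|^{2b/k}d\mu\leq\frac{Ck}b\|f\|_s^2 .
\]
By \eqref{eq:tame} and the Cauchy--Schwarz inequality, $m_j$ has norm at most
$C\sqrt k\|f\|_s$ in $L^1(2B_j)$, and hence so has $m-m_j$. The submean
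inequality gives $|m-m_j|^2\leq C_bk\|f\|_s^2$ on $B_j$. This proves
\eqref{eq:OT}.

Finally take $f=\ell$ and write $ms=\ell-zs$ with $z\in\C$. By
\eqref{eq:basic},
\[
(1+|z|^2)^{1/2}=\|ms\|\leq C\sqrt N\|ms\|_{L^1}\leq CN\|m\|_{L^1},
\]
which gives \eqref{eq:L1}.
\end{proof}

With the cutoff function $\zeta$ fixed above, define for $0\neq s\in V$
\[
\tau_s:=\epsilon\log\frac{|s|^2}{\|s\|^2},\qquad
q(s):=\frac{\int_X(Rs/s)\,\zeta(\tau_s)|s|^{2p}d\mu}
{\int_X\zeta(\tau_s)|s|^{2p}d\mu}.
\]
This is a smooth function on $\PP(V)$. If $s$ is smooth and tame, let
$h_s\in s^\perp$ be determined by
\[
\dbar q(s)[f]=\int_{X_s}\langle h_s,f\rangle\,d\nu_s\qquad
\text{for all }f\in V .
\]
For all other $s$ put $h_s=0$.

\begin{lem}\label{lem:grad}
If $s$ is tame, then $|q(s)|\leq C\mathsf r(s)$. If $s$ is also smooth, then
$\|h_s\|_s^2\leq Cbk^{-1}\mathsf r(s)^2$. Consequently
\begin{equation}\label{eq:grad}
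\E\|h_{s_1}\|_{s_1}^2\leq\frac C{bk}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:tame} the denominator of $q(s)$ is $\Psi(s)+\negl$. On
$\{\tau_s\geq-2\}$ we have $|s|^{2\epsilon}\geq e^{-2}$. This gives
$|q(s)|\leq C\mathsf r(s)$ and
\[
\int_{\{\tau_s\geq-2\}}|Rs/s-q(s)|^2|s|^{2p}d\mu\leq C\mathsf r(s)^2 .
\]
Let $f$ and $m$ be as in Lemma \ref{lem:OT}. Since $q$ is homogeneous of
degree $0$, we may differentiate in the direction $ms$ instead of $f$. Since
$R$ is linear, $Rs/s$ depends holomorphically on $s$. Thus
$\dbar q(s)[f]$, multiplied by the denominator of $q(s)$, equals
\[
\int_X\Big(\frac{Rs}s-q(s)\Big)
\Big(p\,\zeta(\tau_s)\,\bar m+\epsilon\,\zeta'(\tau_s)(\bar m-\bar z)\Big)
|s|^{2p}d\mu,\qquad z:=\int_Xm|s|^2d\mu .
\]
Here $|z|\leq k^C\|f\|_s$. By \eqref{eq:OT} with $\beta$ in place of $b$ we
have $p^2\int|m|^2|s|^{2p}d\mu\leq Ck^{-1}\|f\|_s^2$. The function
$\zeta'(\tau_s)$ is supported in $\Omega:=\{-2\leq\tau_s\leq-1\}$, on which
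$|s|^{2p}\leq1\leq e^2|s|^{2\epsilon}$. Moreover $\mu(\Omega)=\negl$. So
\eqref{eq:OT} gives
\[
\epsilon^2\int_\Omega|m-z|^2|s|^{2p}d\mu\leq
C\epsilon^2\Big(\frac kb+\negl\Big)\|f\|_s^2\leq\frac{Cb}k\|f\|_s^2 .
\]
The Cauchy--Schwarz inequality yields the bound on $h_s$, and \eqref{eq:grad}
follows from Proposition \ref{prop:T}.
\end{proof}

\subsection{The covariance estimate}

\begin{prop}\label{prop:cov}
For any bounded real function $u$ we have $\E[G\,Y_u]=o(N)$.
\end{prop}

\begin{proof}
We show that $\limsup_k|\E[G\,Y_u]|/N\leq C/\sqrt b$. This suffices, since
$G$ and $C$ do not depend on $b$.

\emph{Step 1: passing from $G$ to $q$.} The sections $s_i$ form a basis of
$V$, with dual basis $f\mapsto(f/s_i)(x_i)$. Hence
\[
G=\tr T+\sum_{i=1}^N\frac{Rs_i}{s_i}(x_i).
\]
Let $r_i$ be the $i$th term of the sum, multiplied by
$\zeta(\tau_{s_i}(x_i))1_{\{s_i\text{ tame}\}}$. Then $\E|r_i|^2\leq C/b^2$.
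By Proposition \ref{prop:tame}, \eqref{eq:cond} and \eqref{eq:tame}, we have
$G=\tr T+\sum r_i$ with probability $1-\negl$. Both $G$ and $\sum r_i$ are
$O(N)$ in $L^2$, so $\tr T=O(N)$ and $G-\tr T-\sum r_i=\negl$ in $L^1$. With
$u_0=u-\E u(x_1)$ it follows that
\[
N^{-1}\E[G\,Y_u]=(N-1)\E[r_1u_0(x_2)]+O(1/b)+o(1).
\]
The expectation of $r_1$ given $x_2,\dots,x_N$ is
$(1+\negl)q(s_1)1_{\{s_1\text{ tame}\}}$, which is bounded in $L^2$ by Lemma
\ref{lem:grad}. Let $\Pi$ be the nearest point projection of $\C$ onto the
disc of radius $N^2$, and put $Q:=\Pi(q(s_1))1_{\{s_1\text{ tame}\}}$. The
truncation causes an error $O(N^{-2})$ in $L^1$. With $v$ as in Lemma
\ref{lem:trickle} we get
\begin{equation}\label{eq:step1}
N^{-1}\E[G\,Y_u]=(N-1)\E[Q\,v(x_2)]+O(1/b)+o(1).
\end{equation}
Since $|Q|\leq N^2$ and $\E\,v(x_2)^2\leq C$, the event that $W$ is not tame
contributes $\negl$. If $W$ is tame, then $Q=\Pi(q(s_1))$.

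\emph{Step 2: decomposing $q$ on a tame pencil.} Define the $(0,1)$-form
$\gamma_1$ on $\PP(W)$ as in Lemma \ref{lem:bessel}, using the sections $h_s$
attached to $q$. Put $\gamma_2:=\dbar q-\gamma_1$. Almost surely both forms
are in $L^2$. As $\PP(W)$ has genus zero, we can write $q=q_1+q_2$ on
$\PP(W)$, where $q_j\in H^1$, $\dbar q_j=\gamma_j$ and
$\int q_2\,d\lambda_W=0$. Lemma \ref{lem:bessel} and \eqref{eq:grad} give
\begin{equation}\label{eq:q1}
\E\big[1_{\{W\text{ tame}\}}\mathcal D(q_1)\big]\leq\frac C{Nbk}.
\end{equation}

We next show that $q_2$ is negligible. Put $\Omega:=\{w^{2p}<1/2\}$. Then
$|\gamma_2|\leq\|h_s\|_s\|1_\Omega\ell\|_s$. By tameness and $w\geq|s|$,
\[
\int_\Omega w^{-2p}d\mu\leq C_0\,2^{1-a/p}=\negl .
\]
The Green representation on the sphere gives
$|q_2(s')|\leq C\int|\gamma_2(s)|\,d(s,s')^{-1}d\lambda_W(s)$. Since
$d(s,\pi(x))^{-1}\leq1+|(\ell/s)(x)|$, it follows from \eqref{eq:L1} that
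\[
\int_X|q_2\circ\pi|\,d\mu\leq k^C\int_{\PP(W)}\|h_s\|_s\,
\|1_\Omega\ell\|_s\,\|\ell\|_s\,d\lambda_W .
\]
Splitting the last norm over $\Omega$ and its complement shows that
\[
\|1_\Omega\ell\|_s\|\ell\|_s\leq3\,\|w^p\ell\|_s\,\|1_\Omega w^{-p}\ell\|_s.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:coarea},
\[
\int_X|q_2\circ\pi|\,d\mu\leq k^C
\Big(\int_X\|h_{\pi(x)}\|^2_{\pi(x)}w^{2p}d\mu\Big)^{1/2}
\Big(\int_\Omega w^{-2p}d\mu\Big)^{1/2}.
\]
Recall that $s_1=\pi(x_2)$ and that $\mu_2$ is comparable to
$w^{2p}\mu\le C\mu$. So \eqref{eq:grad} yields
\begin{equation}\label{eq:q2}
\E\big[1_{\{W\text{ tame}\}}|q_2(s_1)|\big]=\negl .
\end{equation}

\emph{Step 3: conclusion.} We have $|\Pi(q)-\Pi(q_1)|^2\leq2N^2|q_2|$. By
\eqref{eq:q2} and the Cauchy--Schwarz inequality we may thus replace $Q$ by
$\Pi(q_1(s_1))$ on the event that $W$ is tame, at the cost of $\negl$. Since
$\Pi$ is $1$-Lipschitz, $\mathcal D(\Pi\circ q_1)\leq\mathcal D(q_1)$. Lemma
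\ref{lem:pencil}, Lemma \ref{lem:trickle} and \eqref{eq:q1} now give
\[
|\E[Q\,v(x_2)]|\leq C\Big(\frac1{Nbk}\Big)^{1/2}\Big(\frac kN\Big)^{1/2}
+\negl=\frac C{N\sqrt b}+\negl .
\]
Inserting this in \eqref{eq:step1} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:can}}

First let $u$ be smooth and take $\chi:=(\beta-\Delta)^{-1}u$. Since $dV=\mu$
we have $\dv\xi=\Delta\chi$. So \eqref{eq:GS} and $\E S=0$ give
\[
Y_u+S=\beta(G-\E G),\qquad\text{and hence}\qquad
\beta\Var G=\E[Y_u\bar G]+\E[S\bar G].
\]
The first term is $o(N)$ by Proposition \ref{prop:cov}. For the second, let
$\xi'$ be the $(1,0)$-vector field obtained by contracting $\dbar\xi$ with
$\bar\xi$. By \eqref{eq:dbarA}, off $\{D=0\}$,
\[
\bar\Xi G=\frac1k\sum_{i=1}^N\frac{\nabla_{\xi'}s_i}{s_i}(x_i).
\]
Apply \eqref{eq:ward} with $F=\bar G$, and then integrate by parts in $x_i$
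using \eqref{eq:cond}. This gives
\[
\overline{\E[S\bar G]}=-\E[\bar\Xi G]=\frac N\beta\,\E[(\dv\xi')(x_1)],
\]
which is $o(N)$ by \eqref{eq:one}, because $\int\dv\xi'\,d\mu=0$. Thus
$\E|Y_u+S|^2=o(N)$. By \eqref{eq:one} and \eqref{eq:var} we also have
$\delta_N\to\mu$ in probability and $\E Y_u^2=O(N)$. Lemma \ref{lem:stein}
with $t_k=1$ gives the CLT and the convergence of the variance, with
$-\int u\Delta\chi\,d\mu=\sigma^2_\beta(u)$.

The uniform bound \eqref{eq:var} extends both statements to all
$u\in L^2(\mu)$ by approximation. By linearity in $u$ we get joint
convergence for finitely many test functions, and in particular Corollary
\ref{cor:can}. Finally, \eqref{eq:var} and Weyl's law show that
\[
\E\big\|\sqrt N(\delta_N-\E\delta_N)\big\|^2_{H^{-t}}\leq
C\sum_j(1+\lambda_j)^{-t}<\infty\qquad\text{for }t>n,
\]
where the $\lambda_j$ are the eigenvalues of $-\Delta$. Rellich's theorem
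then gives tightness in $H^{-t}$ for every $t>n$, which proves the last
assertion.\qed

\section{Concluding remarks}

\subsection{The role of the hypothesis (H)}

The variance bound \eqref{eq:var} holds for every $\beta>0$ without any
curvature assumption. The proof shows that the CLT holds whenever the
conclusion of Proposition \ref{prop:T} does. We do not know whether that
proposition is true without (H).

\subsection{Centering and other temperatures}

Our linear statistics are centered by their expectations. We do not estimate
the bias $\E\delta_N-\mu$ at the scale $N^{-1/2}\sim k^{-n/2}$. By analogy
with the Bergman kernel expansion it may well be visible at that scale in
higher dimensions. The arguments use $0<\beta/k\leq1$ in an essential way.
They do not cover $\beta_k>k$, nor the negative temperatures which arise on
Fano manifolds.

\end{document}
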